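\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{abra}{Abrahamse's Theorem}
\newtheorem*{ghr}{Hyponormality of block Toeplitz operators}
\newtheorem*{zlz}{Zhu-Lu-Zu's Theorem}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Normal or analytic up to a square root]{Subnormal Toeplitz operators are either normal or analytic up to a square root}
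\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Halmos asked whether every subnormal Toeplitz operator is either normal or analytic. The answer is negative in general, and the known positive results concern symbols of bounded type and a few other special classes. In this paper we prove that for an arbitrary bounded symbol the answer is affirmative up to a square root: if $T_\varphi$ is subnormal and not normal, then $(\varphi-f)^2\in H^\infty$ for some $f\in H^\infty$. The same holds for $2$-hyponormal operators, and we characterize by their symbols the Toeplitz operators that have a partially normal extension. If only $T_\varphi$ and $T_\varphi^2$ are hyponormal, then either $T_\varphi$ is normal or $\varphi$ is algebraic of degree at most three over the Nevanlinna class. For non-degenerate $n\times n$ symbols the corresponding degrees are $2n$ and $3n$. All these bounds are attained.
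\end{abstract}

\maketitle

\section{Introduction}

Much of our knowledge of non-normal operators comes from concrete classes in which an operator is encoded by a function. For Toeplitz operators this encoding settles two basic questions: normality was described in terms of the symbol by Brown and Halmos \cite{BH}, and hyponormality by Cowen \cite{Cow88}. Subnormality lies between these two properties and is far less understood. This paper determines what kind of function the symbol of a subnormal Toeplitz operator has to be.

Let $H^2(\C^n)$ be the $\C^n$-valued Hardy space of the unit circle $\T$, and let $P$ be the orthogonal projection of $L^2(\C^n)$ onto it. For $\Phi\in L^\infty(\M_n)$, the \textit{block Toeplitz operator} $T_\Phi$ is given by $T_\Phi f=P(\Phi f)$. It is called \textit{analytic} if $\Phi\in H^\infty(\M_n)$. Scalar symbols are denoted by lower case letters. An operator $T$ is \textit{hyponormal} if $[T^*,T]=T^*T-TT^*\ge0$, and \textit{subnormal} if it has a normal extension. Halmos's Problem 5 \cite{Hal} reads:
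\begin{center}
\textit{Is every subnormal Toeplitz operator either normal or analytic?}
\end{center}
Cowen and Long \cite{CoL} gave a counterexample built from the conformal map onto an ellipse; see also Sun \cite{Sun} and Cowen \cite{Cow86}. The main positive result concerns functions of \textit{bounded type}, that is, quotients of two $H^\infty$ functions. These form a field, which we denote by $\N$.

\begin{abra}[\cite{Ab}]
Suppose $\varphi\in L^\infty$ and $\varphi$ or $\bar\varphi$ belongs to $\N$. If $T_\varphi$ is hyponormal and $\ker[T_\varphi^*,T_\varphi]$ is invariant under $T_\varphi$, then $T_\varphi$ is either normal or analytic.
\end{abra}

Nakazi and Takahashi \cite{NT} reached the same conclusion for subnormal $T_\varphi$ when $\varphi=q\bar\varphi$ with $q$ a finite Blaschke product. These two theorems are the partial answers recorded in the recent paper \cite{ACHLP}.

Work on matrix-valued symbols starts from the following extension of Cowen's theorem \cite{Cow88,NT}, due to Gu, Hendricks and Rutherford. Put
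$$\mathcal E(\Phi)=\{K\in H^\infty(\M_n):\ \|K\|_\infty\le1,\ \Phi-K\Phi^*\in H^\infty(\M_n)\}.$$

\begin{ghr}[\cite{GHR}]
$T_\Phi$ is hyponormal if and only if $\Phi^*\Phi=\Phi\Phi^*$ a.e.\ and $\mathcal E(\Phi)$ is nonempty.
\end{ghr}

Curto and Lee \cite{CL01} observed that for trigonometric polynomials the hyponormality of $T_\varphi$ and $T_\varphi^2$ already forces Halmos's alternative. Curto, Hwang and Lee \cite{CHL12} proved this for rational matrix symbols under a coprimeness condition, and asked about symbols of bounded type \cite[Problem 10.6]{CHL19}. Their question was answered by Zhu, Lu and Zu.

\begin{zlz}[\cite{ZLZ}]
Suppose that $\Phi,\Phi^*\in L^\infty(\M_n)$ have entries in $\N$, and that $\Phi=\Phi_1\bar\theta$, where $\theta$ is a scalar inner function and $\Phi_1\in H^\infty(\M_n)$ is right coprime to $\theta I_n$. If $T_\Phi$ and $T_\Phi^2$ are hyponormal, then $T_\Phi$ is either normal or analytic.
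\end{zlz}

For $n=1$ such a factorization always exists, and this case is attributed in \cite{ZLZ} to Curto and Lee. The proofs of these bounded type theorems use the inner functions that describe the kernels of the associated Hankel operators. A scalar symbol outside $\N$ has an injective Hankel operator, so no such inner function is available. This is also where all counterexamples to Halmos's problem lie.

\begin{prob}
What remains of the alternative ``normal or analytic'' when nothing is assumed about the symbol?
\end{prob}

Following \cite{CL02}, an operator $T$ on $\HH$ is \textit{weakly subnormal} if it has an extension $\widehat T$ with $\widehat T^*\widehat Tf=\widehat T\widehat T^*f$ for all $f\in\HH$. Such an extension is called \textit{partially normal}. Subnormal operators are weakly subnormal. By \cite{CJP}, so are \textit{$2$-hyponormal} operators, which are those with $([T^{*j},T^i])_{i,j=1}^2\ge0$. Our main result is the following.

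\begin{theorem}\label{main}
Let $\varphi\in L^\infty$, and suppose that $T_\varphi$ is subnormal, or merely weakly subnormal. Then either $T_\varphi$ is normal, or there exists $f\in H^\infty$ such that
$$(\varphi-f)^2\in H^\infty .$$
\end{theorem}

Thus the symbol of a non-normal subnormal Toeplitz operator is a boundary branch of a bounded analytic function on a two-sheeted cover of the disk. The square cannot be removed, by the example of Cowen and Long.

Theorem \ref{main} comes from a characterization of weak subnormality. For $k$ in the unit ball of $H^\infty$, let $\HH(k)=\ran(I-T_kT_k^*)^{1/2}$ be the de Branges-Rovnyak space \cite{Sar}.

\begin{theorem}\label{char}
Suppose $T_\varphi$ is hyponormal but neither normal nor analytic, and let $k\in\mathcal E(\varphi)$. Then $T_\varphi$ is weakly subnormal if and only if there exists $c\in H^\infty$ such that
\begin{description}
\item[i] $\bar\varphi\,(c-\varphi)\in H^\infty$;
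\item[ii] $T_{\varphi'}\HH(k)\subset\HH(k)$, where $\varphi'=c-k\bar\varphi$.
\end{description}
In this case $\varphi+\varphi'$ and $\varphi\varphi'$ belong to $H^\infty$. Condition {\bf ii} is automatic if $\|k\|_\infty<1$, and it is equivalent to $\overline{\varphi'}\in H^\infty$ if $k$ is inner.
\end{theorem}

We next remove the bounded type assumption from the problem studied in \cite{CHL12,CL01,ZLZ}. Define the \textit{degree} $\deg_\N\Phi$ as the least degree of a nonzero polynomial $q\in\N[X]$ with $q(\Phi)=0$ a.e., and as $\infty$ if there is no such polynomial. A scalar symbol has degree $1$ exactly when it is of bounded type.

\begin{theorem}\label{poly}
Let $\varphi\in L^\infty$ and let $p\in\C[X]$ have degree $d\ge2$. If $T_\varphi$ and $p(T_\varphi)$ are hyponormal, then either $T_\varphi$ is normal or $\deg_\N\varphi\le d+1$.
\end{theorem}

Call $\Phi\in L^\infty(\M_n)$ \textit{degenerate} if there are unit vectors $\xi,\eta\in\C^n$ such that $\Phi\xi-\Phi^*\eta$ is co-analytic. For $n=1$ this says precisely that $T_\Phi$ is normal \cite{BH}.

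\begin{theorem}\label{block}
Let $\Phi\in L^\infty(\M_n)$ be non-degenerate.
\begin{enumerate}
\item If $T_\Phi$ is weakly subnormal, then $\Phi^*\Phi=C\Phi^*-E$ for some $C,E\in H^2(\M_n)$, and $\deg_\N\Phi\le2n$.
\item If $T_\Phi$ and $T_\Phi^2$ are hyponormal, then $\deg_\N\Phi\le3n$.
\end{enumerate}
Both bounds are attained for every $n$.
\end{theorem}

As applications, Halmos's question has an affirmative answer in each of the following cases:
\begin{itemize}
\item the analytic or the co-analytic part of $\varphi$ is entire, the other part being arbitrary;
\item $\varphi$ is piecewise rational;
\item $\varphi=q\bar\varphi$ for an arbitrary inner function $q$.
\end{itemize}
We also find all $g\in H^\infty$ that make $T_{f+\bar g}$ subnormal, for every $f\in H^\infty$ with $\deg_\N\bar f\ne2$. The problem of describing these $g$ goes back to Cowen's survey \cite{CowS}. We do not determine which of the operators in Theorem \ref{char} are subnormal; see Remark \ref{notsuff}.

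The proofs replace inner functions by linear algebra over $\N$. The range of $[T_\Phi^*,T_\Phi]^{1/2}$ may be infinite-dimensional, but it lies in a finite-dimensional vector space over the conjugate of $\N$. Its invariance under $T_\Phi^*$ therefore yields an algebraic equation. Some ingredients have precedents. For finite Blaschke products, the invariance of the range of the self-commutator was used in \cite{NT,ACHLP}. Expanding $[T_\Phi^{*2},T_\Phi^2]$ in Hankel operators follows \cite{CHL12,ZLZ}. The link between Hankel operators and independence over $\N$ originates in \cite{Ab} and was studied systematically by Kang \cite{Kang}.

The paper has three further sections. Section 2 collects the facts we need about $\N$, weak subnormality and self-commutators. Section 3 treats hyponormal polynomials in a Toeplitz operator and contains the proofs of Theorem \ref{poly} and Theorem \ref{block}(2). In Section 4 we prove Theorem \ref{block}(1), Theorem \ref{char} and Theorem \ref{main}, and give the applications.

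\section{Preliminaries}

Write $P_-=I-P$ and $H^2_-=P_-L^2(\C^n)$. For $F\in H^\infty(\M_n)$, define $\Lambda_F$ on $H^2_-$ by $\Lambda_Fv=P_-(Fv)$. Then
\begin{equation}\label{lam}
\Lambda_F\Lambda_{F'}=\Lambda_{FF'},\qquad \Lambda_F^*v=F^*v,\qquad P_-(Fy)=\Lambda_FP_-y
\end{equation}
for $v\in H^2_-$ and $y\in L^2(\C^n)$. In particular, $\Lambda_\theta$ has dense range for every nonzero scalar $\theta\in H^\infty$.

\subsection{Algebraic symbols}
The field $\N$ contains every space $H^p$, and a nonzero element of $\N$ is nonzero a.e. The measurable functions on $\T$ form a vector space over $\N$, and $\deg_\N\varphi$ is the dimension of the subspace spanned by the powers of $\varphi$. Let $\overline\N$ be the field of complex conjugates of elements of $\N$. Note that $H^2_-\subset\overline\N^{\,n}$.

\begin{lemma}\label{indep}
Let $\chi_1,\dots,\chi_m\in L^\infty$, and suppose $1,\chi_1,\dots,\chi_m$ are linearly independent over $\N$. Then the vectors $(P_-(\chi_jh))_{j=1}^m$, $h\in H^2$, are dense in $(H^2_-)^m$.
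\end{lemma}
\begin{proof}
If $(y_j)\in(H^2_-)^m$ is orthogonal to these vectors, then $\sum\bar\chi_jy_j\in H^2_-$. Conjugation gives $\sum\bar y_j\chi_j\in H^2$ with $\bar y_j\in H^2$. By independence, every $y_j$ is zero.
\end{proof}

\begin{lemma}\label{CH}
Let $V$ be the block column with entries $I_n,\Phi^*,\dots,\Phi^{*(m-1)}$. If $V\Phi=WV$ for some $mn\times mn$ matrix $W$ over $\N$, then $\deg_\N\Phi\le mn$.
\end{lemma}
\begin{proof}
Let $q(X)=\det(XI-W)$. By the Cayley-Hamilton theorem, $Vq(\Phi)=q(W)V=0$. The first block of this identity is $q(\Phi)=0$.
\end{proof}

\subsection{Weak subnormality}
We use Douglas's lemma \cite{Dou}: the conditions $\ran X\subset\ran Y$, $XX^*\le\gamma YY^*$ for some $\gamma>0$, and $X=YZ$ for some bounded $Z$ are equivalent. In particular, $\ran X=\ran(XX^*)^{1/2}$. The next lemma is a form of the criterion in \cite{CL02}.

\begin{lemma}\label{weak}
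An operator $T$ is weakly subnormal if and only if $D=[T^*,T]\ge0$ and $\ran D^{1/2}$ is invariant under $T^*$. In this case $\ker D$ is invariant under $T$.
\end{lemma}
\begin{proof}
The extension $\left(\begin{smallmatrix}T&X\\0&T_1\end{smallmatrix}\right)$ is partially normal exactly when $D=XX^*$ and $T^*X=XT_1^*$. These equations give $T^*\ran X\subset\ran X=\ran D^{1/2}$ and $T\ker X^*\subset\ker X^*=\ker D$. Conversely, take $X=D^{1/2}$ and obtain $T_1$ from Douglas's lemma.
\end{proof}

\subsection{The self-commutator}\label{setup}
The following notation is used throughout. Let $T=T_\Phi$ be hyponormal, put $\Psi=\Phi^*$, and fix $K\in\mathcal E(\Phi)$. Then $\Phi$ and $\Psi$ commute, and for some $G\in H^\infty(\M_n)$,
\begin{equation}\label{cowen}
\Phi=K\Psi+G,\qquad \Psi=\Phi K^*+G^*.
\end{equation}
Define the Hankel operators $A,B:H^2(\C^n)\to H^2_-$ by
$$Af=P_-(\Psi f),\qquad Bf=P_-(\Phi f).$$
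Then $A^*v=P(\Phi v)$ and $B=\Lambda_KA$. Since $\|\Phi f\|=\|\Psi f\|$, we have
\begin{equation}\label{D}
D=[T^*,T]=A^*A-B^*B=A^*MA,\qquad M:=I-\Lambda_K^*\Lambda_K\ge0 .
\end{equation}
For $\xi\in\C^n$ we have $\Lambda_K(\bar z\xi)=\bar zK(0)\xi$, and hence
\begin{equation}\label{omega}
M(\bar z\xi)=\bar z\,\Omega\xi,\qquad\Omega:=I_n-K^*K(0).
\end{equation}

\begin{lemma}\label{nondeg}
If $\Phi$ is non-degenerate, or if $n=1$ and $T$ is not normal, then $\|K(0)\|<1$. Whenever $\|K(0)\|<1$, the function $\Omega$ has a bounded co-analytic inverse.
\end{lemma}
\begin{proof}
Suppose $\|K(0)\|=1$, and choose unit vectors $\xi,\eta$ with $K(0)^*\eta=\xi$. The function $K^*\eta$ has norm at most $1$ a.e.\ and has mean $\xi$, so it equals $\xi$ a.e. By \eqref{cowen}, $\Psi\eta-\Phi\xi=G^*\eta$. Thus $\Phi$ is degenerate. If $n=1$, then $K$ is a unimodular constant, so $M=0$ and $T$ is normal. The last assertion follows from the Neumann series for $\Omega^{-1}$.
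\end{proof}

In the scalar case we write $\psi=\bar\varphi$ and $\varphi=k\psi+g$. If $T_\varphi$ is not analytic, then $k\ne0$. Writing $\varphi=\varphi_++\overline{\varphi_-}$ with $\varphi_\pm\in H^2$, we see that $\psi$, $\overline{\varphi_+}$ and $\overline{\varphi_-}$ each have the form $a\varphi+b$ with $a,b\in\N$ and $a\ne0$. Therefore
\begin{equation}\label{degs}
\deg_\N\varphi=\deg_\N\psi=\deg_\N\overline{\varphi_+}=\deg_\N\overline{\varphi_-}.
\end{equation}

\section{Hyponormal polynomials in Toeplitz operators}

Since $Tf=\Phi f-Bf$ and $T^*f=\Psi f-Af$, induction gives
\begin{equation}\label{powers}
T^jf=\Phi^jf-\sum_{i=0}^{j-1}\Phi^{j-1-i}BT^if,\qquad
T^{*j}f=\Psi^jf-\sum_{i=0}^{j-1}\Psi^{j-1-i}AT^{*i}f .
\end{equation}
By \eqref{cowen} and the commutativity of $\Phi$ and $\Psi$,
\begin{equation}\label{lead}
\Phi^a\Psi^b=K^a\Psi^{a+b}+\sum_{j<a+b}F_j\Psi^j\qquad\text{with }F_j\in H^\infty(\M_n).
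\end{equation}
These formulas express the self-commutator of a polynomial in $T$ as a Hermitian form in the vectors $P_-(\Psi^jf)$. The vector of highest order occurs in this form only linearly, and positivity forces its coefficient to vanish.

\subsection{The proof of Theorem \ref{poly}}
Suppose that $T$ is not normal and that $m=\deg_\N\varphi\ge d+2$, where $m=\infty$ is allowed. Then $k\ne0$ and $|k(0)|<1$, and $\deg_\N\psi=m$ by \eqref{degs}. We may assume that $p$ is monic.

\medskip
Step 1: Independent variables.

Let $\ell=\min\{m-1,2d-1\}$, so that $d+1\le\ell\le2d-1$. The functions $1,\psi,\dots,\psi^\ell$ are independent over $\N$. If $\ell<2d-1$, they span all powers of $\psi$. In either case we can clear denominators and find a nonzero $\theta\in H^\infty$ with
$$\theta\psi^j\in H^\infty+H^\infty\psi+\dots+H^\infty\psi^\ell\qquad(0\le j\le2d-1).$$
For $h\in H^2$ put $f=\theta h$ and $u_j=P_-(\psi^jh)$, $1\le j\le\ell$. By Lemma \ref{indep}, the tuples $(u_1,\dots,u_\ell)$ are dense in $(H^2_-)^\ell$.

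Let $O_j$ stand for the value at $(u_1,\dots,u_j)$ of a bounded linear map that does not depend on $h$, and let $O_0=0$. By \eqref{lam} and \eqref{lead},
\begin{equation}\label{mon}
P_-(\varphi^a\psi^bf)=
\begin{cases}\Lambda_k^a\Lambda_\theta u_{a+b}+O_{a+b-1},&1\le a+b\le\ell,\\
O_\ell,&\ell<a+b\le2d-1.\end{cases}
\end{equation}
Multiply the identities \eqref{powers} by $\varphi$ and $\psi$, respectively, and apply $P_-$. Induction on $i$ then gives, for $0\le i\le d-1$,
\begin{equation}\label{BT}
BT^if=\Lambda_k^{i+1}\Lambda_\theta u_{i+1}+O_i,\qquad AT^{*i}f=\Lambda_\theta u_{i+1}+O_i .
\end{equation}

\medskip
Step 2: The self-commutator of $p(T)$.

By \eqref{powers}, there are monic polynomials $p_i$ of degree $d-1-i$ such that
$$p(T)f=p(\varphi)f-\sum_{i=0}^{d-1}p_i(\varphi)BT^if,\qquad
p(T)^*f=\overline{p(\varphi)}f-\sum_{i=0}^{d-1}\overline{p_i(\varphi)}AT^{*i}f .$$
Put $\alpha_i=P_-\big(p_i(\varphi)\overline{p(\varphi)}f\big)$ and $\beta_i=P_-\big(\overline{p_i(\varphi)}p(\varphi)f\big)$. On expanding the squared norms, the terms $\|p(\varphi)f\|^2$ cancel, and we obtain
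\begin{equation}\label{form}
\|p(T)f\|^2-\|p(T)^*f\|^2
=2\re\sum_{i=0}^{d-1}\big(\langle\alpha_i,AT^{*i}f\rangle-\langle\beta_i,BT^if\rangle\big)+Q_0,
\end{equation}
where $Q_0$ is a bounded Hermitian form in $(u_1,\dots,u_d)$. By \eqref{mon} and \eqref{BT}, the right side is a bounded Hermitian form $Q$ in $(u_1,\dots,u_\ell)$. It is nonnegative on a dense set, and hence on all of $(H^2_-)^\ell$.

\medskip
Step 3: The coefficient of $u_\ell$.

Let $r=2d-\ell$, so that $1\le r\le d-1$. Evaluate $Q$ at a tuple with $u_r=u$, $u_\ell=w$ and all other entries zero. Since $\ell>d$, the vector $w$ can enter only through the $\alpha_i$ and $\beta_i$. These involve monomials in $\varphi,\psi$ of total degree at most $2d-1-i$. There are three cases.
\begin{itemize}
\item If $i>r-1$, this degree is less than $\ell$, so $w$ does not occur.
\item If $i<r-1$, both vectors in \eqref{BT} are zero.
\item If $i=r-1$, the vectors in \eqref{BT} are $\Lambda_k^r\Lambda_\theta u$ and $\Lambda_\theta u$, while
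$$\alpha_i=\Lambda_k^{d-r}\Lambda_\theta w+O_{\ell-1},\qquad\beta_i=\Lambda_k^d\Lambda_\theta w+O_{\ell-1}.$$
\end{itemize}
Therefore
$$0\le Q=Q_1(u)+2\re\big\langle(I-\Lambda_k^{*r}\Lambda_k^r)\Lambda_k^{d-r}\Lambda_\theta w,\ \Lambda_\theta u\big\rangle,$$
where $Q_1(u)$ does not depend on $w$. As $w$ is arbitrary, the inner product vanishes for all $u$ and $w$. The operators $\Lambda_\theta$ and $\Lambda_k$ have dense range, so $\Lambda_k^r$ is an isometry. But $\|\Lambda_k^r\bar z\|=|k(0)|^r<1$. This contradiction proves the theorem. \qed

\subsection{Matrix-valued symbols}
For matrix symbols the vectors $P_-(\Psi^jf)$ may be partly dependent and partly independent. We handle this by duality.

\begin{proposition}\label{square}
Suppose $T_\Phi$ and $T_\Phi^2$ are hyponormal and $\|K(0)\|<1$. Then there are $n\times n$ matrices $Y_0,Y_1,Y_2$ over $\N$ with
\begin{equation}\label{cubic}
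K\Psi^3=Y_0+Y_1\Psi+Y_2\Psi^2 ,
\end{equation}
and $\deg_\N\Phi\le3n$.
\end{proposition}
\begin{proof}
For $f\in H^2(\C^n)$ put $u_j=P_-(\Psi^jf)$, $j=1,2,3$. By \eqref{powers},
$$T^2f=\Phi^2f-\Phi Bf-BTf,\qquad T^{*2}f=\Psi^2f-\Psi Af-AT^*f.$$
Here $Af=u_1$ and $Bf=\Lambda_Ku_1$. The vectors $BTf$, $AT^*f$ and $P_-(\Phi^2f)$ are bounded linear functions of $(u_1,u_2)$. When the squared norms are expanded, $u_3$ appears only in the two terms
\begin{align*}
\langle\Phi^2f,\Phi Bf\rangle&=\langle\Lambda_K^2u_3+O_2,\Lambda_Ku_1\rangle,\\
\langle\Psi^2f,\Psi Af\rangle&=\langle\Lambda_Ku_3+O_2,u_1\rangle ,
\end{align*}
where we have used \eqref{lead}. Since $\|\Phi^2f\|=\|\Psi^2f\|$, it follows that
\begin{equation}\label{pos}
0\le\|T^2f\|^2-\|T^{*2}f\|^2=2\re\langle M\Lambda_Ku_3,u_1\rangle+Q_0(u_1,u_2)
\end{equation}
with a bounded Hermitian form $Q_0$. The right side remains nonnegative on the closure $\mathcal Z$ of the set of all triples $(u_1,u_2,u_3)$. We have
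$$\mathcal Z^\perp=\{(y_1,y_2,y_3)\in(H^2_-)^3:\ \Phi y_1+\Phi^2y_2+\Phi^3y_3\in H^2_-\}.$$
Let $\mathcal Y$ be the set of third coordinates of elements of $\mathcal Z^\perp$.

We first show that $K^*\ker A^*\subset\mathcal Y$. If $A^*y=0$, then $y'=\Phi y\in H^2_-$. Two applications of \eqref{cowen} give
$$\Phi^3K^*y=\Phi\Psi y'-\Phi^2G^*y=\Phi^2(K^*y'-G^*y)+\Phi G^*y',$$
so $K^*y\in\mathcal Y$.

Now let $w\in H^2_-$ be orthogonal to $\mathcal Y$. Then $(0,0,w)\in\mathcal Z$. Adding arbitrary multiples of this triple in \eqref{pos} shows that $M\Lambda_Kw\perp\ran A$. By the preceding paragraph $\Lambda_Kw\perp\ker A^*$, that is, $\Lambda_Kw$ lies in the closure of $\ran A$. Hence $\langle M\Lambda_Kw,\Lambda_Kw\rangle=0$, and so $M\Lambda_Kw=0$. Taking orthogonal complements, we conclude that $K^*MH^2_-$ is contained in the closure of $\mathcal Y$.

Consider the $\overline\N$-linear space
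$$\mathcal V=\big\{y\in\overline\N^{\,n}:\ \Phi^3y\in\overline\N^{\,n}+\Phi\overline\N^{\,n}+\Phi^2\overline\N^{\,n}\big\}.$$
Like every subspace of $\overline\N^{\,n}$, it is the kernel of a matrix over $\overline\N$. After clearing denominators, the entries of this matrix are bounded. Thus $\mathcal V\cap H^2_-$ is closed in $H^2_-$. It contains $\mathcal Y$, and therefore it contains $K^*MH^2_-$. By \eqref{omega}, the columns of $K^*\Omega$ belong to $\mathcal V$. Since $\Omega$ is invertible over $\overline\N$, so do the columns of $K^*$. Taking adjoints gives \eqref{cubic}.

Finally, $\Psi^j\Phi=K\Psi^{j+1}+G\Psi^j$, and so
$$\begin{pmatrix}I_n\\\Psi\\\Psi^2\end{pmatrix}\Phi=
\begin{pmatrix}G&K&0\\0&G&K\\Y_0&Y_1&Y_2+G\end{pmatrix}\begin{pmatrix}I_n\\\Psi\\\Psi^2\end{pmatrix}.$$
Lemma \ref{CH} completes the proof.
\end{proof}

Together with Lemma \ref{nondeg}, this proves Theorem \ref{block}(2). The next example shows that degree three occurs.

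\begin{example}\label{ex3}
Let $\chi(e^{it})=(1+e^{it})e^{it/3}$ for $|t|\le\pi$. This function is Lipschitz on $\T$, so $P\chi$ and $f=\overline{P_-\chi}$ belong to $H^\infty$. It is a root of $X^3-z(1+z)^3$. This cubic has no root in $\N$, as one sees from the order of vanishing at $0$, and so it is irreducible. Hence $\bar f=\chi-P\chi$ has degree $3$ and satisfies a monic cubic equation over $H^\infty$. We claim that for large $\tau>0$ the symbol
$$\varphi=f+\tfrac12\bar f+i\tau,$$
which has degree $3$, makes both $T_\varphi$ and $T_\varphi^2$ hyponormal.

Put $R=T_f+\frac12T_f^*$ and $Hh=P_-(\bar fh)$. Then
$$[T_\varphi^*,T_\varphi]=[R^*,R]=D=\tfrac34H^*H\ge0.$$
For $h\in H^2$ let $u=Hh$ and $w=P_-(\bar f^2h)$. We have $HT_fh=\Lambda_fu$ and $HT_f^*h=w-P_-(\bar fu)$, and therefore
$$HRh=\tfrac12w+O(\|u\|),\qquad HR^*h=w+O(\|u\|).$$
The cubic equation gives $P_-(\bar f^3h)=O(\|u\|+\|w\|)$. Consequently $HR^*Rh$ and $HRR^*h$ are also $O(\|u\|+\|w\|)$. With $Z=[R^*,R^2]=DR+RD$,
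$$\langle[T_\varphi^{*2},T_\varphi^2]h,h\rangle=4\tau^2\langle Dh,h\rangle+4\tau\operatorname{Im}\langle Zh,h\rangle+\langle(R^*Z+ZR^*)h,h\rangle .$$
The estimates above yield
\begin{align*}
\tfrac43\langle Zh,h\rangle&=\tfrac12\langle w,u\rangle+\langle u,w\rangle+O(\|u\|^2),\\
\tfrac43\langle(R^*Z+ZR^*)h,h\rangle&=\tfrac54\|w\|^2+O(\|u\|^2+\|u\|\|w\|).
\end{align*}
Thus, with a constant $\gamma$ independent of $h$ and of $\tau\ge1$,
$$\tfrac43\langle[T_\varphi^{*2},T_\varphi^2]h,h\rangle\ge(4\tau^2-\gamma\tau)\|u\|^2-(2\tau+\gamma)\|u\|\|w\|+\tfrac54\|w\|^2 .$$
The right side is nonnegative for large $\tau$, which proves the claim.
\end{example}

\begin{remark}
By Theorem \ref{main}, the operator in Example \ref{ex3} is not weakly subnormal. We do not know whether the bound in Theorem \ref{poly} is attained for $d\ge3$.
\end{remark}

\section{Subnormality of block Toeplitz operators}

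\subsection{The quadratic relation}
We keep the notation of Section \ref{setup} and put $\HH_-=\ran M^{1/2}$.

\begin{lemma}\label{key}
A hyponormal operator $T_\Phi$ is weakly subnormal if and only if for every $x\in\HH_-$ there exists $x'\in\HH_-$ such that
\begin{equation}\label{keyeq}
\Psi\Phi x-\Phi\big(K^*P_-(\Phi x)+x'\big)\in H^2_- .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{D} and Douglas's lemma,
$$\ran D^{1/2}=\ran(A^*M^{1/2})=A^*\HH_-.$$
Let $x\in H^2_-$ and $y=P_-(\Phi x)$. Then $A^*x=\Phi x-y$. Since $\Psi y=\Phi K^*y+G^*y$ and $G^*y\in H^2_-$, we get
$$T^*A^*x=P(\Psi\Phi x-\Phi K^*y).$$
Hence \eqref{keyeq} is equivalent to $T^*A^*x=A^*x'$. Now apply Lemma \ref{weak}.
\end{proof}

\begin{proposition}\label{quad}
Suppose $T_\Phi$ is weakly subnormal and $\|K(0)\|<1$. Then there exist $C,E\in H^2(\M_n)$ such that
\begin{equation}\label{ric}
\begin{pmatrix}I_n\\\Psi\end{pmatrix}\Phi=\begin{pmatrix}G&K\\-E&C\end{pmatrix}\begin{pmatrix}I_n\\\Psi\end{pmatrix}.
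\end{equation}
In particular, $\deg_\N\Phi\le2n$.
\end{proposition}
\begin{proof}
By \eqref{omega}, $\bar z\Omega\xi\in\HH_-$ for every $\xi\in\C^n$. Apply Lemma \ref{key} to these vectors as $\xi$ runs through a basis, and multiply by $z$. We obtain
$$\Psi\Phi\,\Omega=\Phi Y_1+Y_0\qquad\text{with }Y_0^*,Y_1^*\in H^2(\M_n).$$
By Lemma \ref{nondeg}, $C=(Y_1\Omega^{-1})^*$ and $E=-(Y_0\Omega^{-1})^*$ belong to $H^2(\M_n)$. Since $\Psi\Phi$ is self-adjoint, taking adjoints gives $\Psi\Phi=C\Psi-E$. This is the second row of \eqref{ric}. The first row is \eqref{cowen}, and Lemma \ref{CH} gives the bound on the degree.
\end{proof}

Together with Lemma \ref{nondeg}, this proves Theorem \ref{block}(1).

\subsection{The proofs of Theorem \ref{char} and Theorem \ref{main}}
Let $n=1$. We first transfer Lemma \ref{key} to $H^2$. The map $Ux=\bar z\bar x$ is an antiunitary involution of $L^2$. It satisfies $UP=P_-U$ and $U(\chi x)=\bar\chi\,Ux$ for $\chi\in L^\infty$. Hence $UMU=I-T_kT_k^*$ and $U\HH_-=\HH(k)$. So $T_\varphi$ is weakly subnormal if and only if for every $x\in\HH(k)$ there exists $x'\in\HH(k)$ with
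\begin{equation}\label{scal}
\varphi\psi x-\psi\big(kP(\psi x)+x'\big)\in H^2 .
\end{equation}

With its range norm, $\HH(k)$ is a Hilbert space contractively contained in $H^2$. We also have
\begin{equation}\label{hank}
P(kv)\in\HH(k)\qquad(v\in H^2_-).
\end{equation}
Indeed, the operator $\Gamma v=P(kv)$ satisfies
$$\Gamma\Gamma^*=T_{|k|^2}-T_kT_k^*\le I-T_kT_k^*,$$
and Douglas's lemma applies.

Proposition \ref{quad} provides coefficients only in $H^2$. The following lemma will be used to show that they are bounded.

\begin{lemma}\label{zero}
Let $k\in H^\infty$ satisfy $\|k\|_\infty\le1$ and $|k(0)|<1$. Let $\omega\in L^\infty$ satisfy $\re\omega\ge\frac12$ a.e. Then the functions in $T_\omega^{-1}\HH(k)$ have no common zero in $\D$.
\end{lemma}
\begin{proof}
The operator $T_\omega$ is invertible because $\re T_\omega\ge\frac12$. Suppose $w\in\D$ is a common zero. Let $\kappa_w$ be the reproducing kernel of $H^2$ at $w$, and put $h=(T_\omega^*)^{-1}\kappa_w\ne0$. Then $h$ is orthogonal to $\HH(k)$ in $H^2$, so $h=T_kT_k^*h$. With $h_1=T_k^*h$ we have $h=kh_1$ and $\|h\|=\|h_1\|$. Since $h_1\ne0$ a.e., it follows that $|k|=1$ a.e.

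The function $F=(k-k(w))(1-\overline{k(w)}k)h_1$ belongs to $H^2$ and vanishes at $w$. Therefore
$$0=\langle F,T_\omega^*h\rangle=\int_\T\omega F\bar h\,dm=\int_\T\omega\,|1-\overline{k(w)}k|^2\,|h_1|^2\,dm ,$$
where $m$ is normalized arc length. Since $|k(w)|<1$, the last integral has positive real part. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
For the sufficiency, let $x\in\HH(k)$ and put
$$x'=cx-kP(\psi x)=\varphi'x+kP_-(\psi x).$$
The first expression shows that $x'\in H^2$. Applying $P$ to the second gives $x'=T_{\varphi'}x+P(kP_-(\psi x))$, which lies in $\HH(k)$ by {\bf ii} and \eqref{hank}. The left side of \eqref{scal} equals $\psi(\varphi-c)x$, which lies in $H^2$ by {\bf i}. Hence $T_\varphi$ is weakly subnormal.

For the necessity, suppose $T_\varphi$ is weakly subnormal. By Lemma \ref{weak} and Abrahamse's Theorem, $\psi\notin\N$. By Lemma \ref{nondeg}, $|k(0)|<1$. The argument has three steps.

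\medskip
Step 1: The second root.

By Proposition \ref{quad} there are $c,e\in H^2$ with $\varphi\psi=c\psi-e$. Put $\varphi'=c-k\psi\in L^2$. Using $\varphi=k\psi+g$, we find
\begin{equation}\label{st}
s:=\varphi+\varphi'=c+g\in H^2,\qquad t:=\varphi\varphi'=cg+ke\in H^2 .
\end{equation}

\medskip
Step 2: Invariance of $\HH(k)$.

Let $x\in\HH(k)$, and let $x'\in\HH(k)$ be as in \eqref{scal}. Substituting $\varphi\psi=c\psi-e$ into \eqref{scal} gives
$$\psi\,\big(cx-kP(\psi x)-x'\big)\in H^1 .$$
The second factor belongs to $H^1\subset\N$, while $\psi\notin\N$. So this factor is zero, and
$$x'=cx-kP(\psi x)=\varphi'x+kP_-(\psi x).$$
In particular $\varphi'x\in L^2$. By \eqref{hank},
$$Yx:=P(\varphi'x)=cx-kP(\psi x)-P(kP_-(\psi x))\in\HH(k).$$
This formula shows that $Y$ is continuous from $\HH(k)$ into $L^1$. By the closed graph theorem, $Y$ is a bounded operator on $\HH(k)$.

\medskip
Step 3: Boundedness of the coefficients.

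Let $\rho=\max\{\|Y\|,\|\varphi\|_\infty\}$ and $|\lambda|>\rho$. The function $\omega=(1-\varphi/\lambda)^{-1}$ is bounded and has real part at least $\frac12$. Put
$$\chi_\lambda=\lambda^2-s\lambda+t=(\lambda-\varphi)(\lambda-\varphi')\in H^2 .$$
For $x\in\HH(k)$, Step 2 shows that $\chi_\lambda x\in H^1\cap L^2=H^2$, and
$$T_\omega(\chi_\lambda x)=\lambda P\big((\lambda-\varphi')x\big)=\lambda(\lambda-Y)x .$$
Since $\lambda-Y$ maps $\HH(k)$ onto itself, we get $T_\omega^{-1}\HH(k)=\chi_\lambda\HH(k)$. By Lemma \ref{zero}, $\chi_\lambda$ has no zero in $\D$.

This holds for every $|\lambda|>\rho$. Thus for each $w\in\D$, both roots of $X^2-s(w)X+t(w)$ have modulus at most $\rho$. It follows that $|s|\le2\rho$ and $|t|\le\rho^2$ on $\D$. Hence $c=s-g\in H^\infty$, and $e=\psi(c-\varphi)\in L^\infty\cap H^2=H^\infty$. This is {\bf i}. Now $\varphi'$ is bounded and $Y$ is the restriction of $T_{\varphi'}$ to $\HH(k)$, which gives {\bf ii}.

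\medskip
It remains to check the last assertions of the theorem. For any $c\in H^\infty$ satisfying {\bf i}, the identities \eqref{st} show that $\varphi+\varphi'$ and $\varphi\varphi'$ lie in $H^\infty$. If $\|k\|_\infty<1$, then $\HH(k)=H^2$ and {\bf ii} is automatic.

If $k$ is inner, then $\HH(k)=H^2\ominus kH^2$. With $b=\overline{\varphi'}$, condition {\bf ii} says that $T_b(kH^2)\subset kH^2$. This is clear when $b\in H^\infty$. Conversely, it implies
$$T_{bk}=T_bT_k=T_kT_k^*T_bT_k=T_kT_b .$$
By \cite{BH}, a product $T_kT_b$ is a Toeplitz operator only if $\bar k$ or $b$ is analytic. Since $k$ is nonconstant, $b\in H^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $T_\varphi$ is analytic, take $f=\varphi$. If it is neither normal nor analytic, Theorem \ref{char} provides $\varphi'$ such that $s=\varphi+\varphi'$ and $t=\varphi\varphi'$ belong to $H^\infty$. Then
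$$(\varphi-s/2)^2=s^2/4-t\in H^\infty .\qedhere$$
\end{proof}

\begin{example}\label{exCL}
Let $0<\alpha<1$, and let $f$ map $\D$ conformally onto the interior of the ellipse $\{\zeta-\alpha\bar\zeta:\zeta\in\T\}$. Cowen and Long \cite{CoL} proved that $T_\varphi$ is subnormal for $\varphi=(f+\alpha\bar f)/(1-\alpha^2)$. Here $|\varphi|=1$ and $\varphi-\alpha\bar\varphi=f$. Thus $k=\alpha$, $c=0$, $\varphi'=-\alpha\bar\varphi$, and
$$(\varphi-f/2)^2=\alpha+f^2/4 .$$
The right side has simple zeros at the preimages of the two foci, so it is not a square in $\N$. Therefore $\varphi$ has degree $2$, and its minimal polynomial is irreducible.
\end{example}

\begin{remark}\label{notsuff}
With $f$ as in Example \ref{exCL}, the function $\bar f$ satisfies a monic quadratic equation over $H^\infty$. Hence Theorem \ref{char} shows that $T_{f+\mu\bar f}$ is weakly subnormal whenever $|\mu|<1$. By \cite{Cow86}, it is subnormal only for $\mu$ in a set of area zero. So the conditions of Theorem \ref{char} do not imply subnormality.
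\end{remark}

\begin{remark}
We can now prove the last assertion of Theorem \ref{block}. Let $\varphi$ be the symbol of Example \ref{exCL} or of Example \ref{ex3}, with $\tau$ large in the second case. Put $\Phi=\operatorname{diag}(\varphi+i,\dots,\varphi+ni)$. Then $T_\Phi$ is subnormal in the first case, and $T_\Phi$, $T_\Phi^2$ are hyponormal in the second. The diagonal entries have distinct irreducible minimal polynomials, so $\deg_\N\Phi$ equals $2n$ or $3n$, respectively. If $\Phi\xi-\Phi^*\eta$ is co-analytic, then comparing analytic parts gives $\xi=\alpha\eta$ or $\xi=\eta/2$. Thus $\Phi$ is non-degenerate.

Non-degeneracy cannot be omitted from Theorem \ref{block}. If $v\in L^\infty$ is real and takes infinitely many values on sets of positive measure, then $\operatorname{diag}(v,z)$ has infinite degree, while its Toeplitz operator is subnormal and not normal.
\end{remark}

\subsection{Toeplitz operators that are either normal or analytic}
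The first application extends the theorem of Curto and Lee \cite{CL01} on trigonometric polynomials. Only one half of the symbol is restricted.

\begin{corollary}\label{entire}
Let $\varphi=\varphi_++\overline{\varphi_-}\in L^\infty$ with $\varphi_\pm\in H^2$. Suppose that $\varphi_+$ or $\varphi_-$ extends to a meromorphic function on $\C$. If $T_\varphi$ and $T_\varphi^2$ are hyponormal, then $T_\varphi$ is either normal or analytic.
\end{corollary}
\begin{proof}
Suppose not, and let $F$ be the part that extends. It has no pole on $\T$, since it lies in $H^2$. By Theorem \ref{poly} and \eqref{degs}, there is a nontrivial relation $\sum a_j\bar F^j=0$ on $\T$ with $a_j\in H^\infty$.

The function $F^\sharp(z)=\overline{F(1/\bar z)}$ is meromorphic in $\C\setminus\{0\}$ and equals $\bar F$ on $\T$. The function $\sum a_j(F^\sharp)^j$ is bounded and analytic in an annulus $r<|z|<1$, and its boundary values on $\T$ are zero. So it vanishes in this annulus, and hence in the punctured disk. Dividing by the leading coefficient gives $F^\sharp(z)=O(|z|^{-N})$ near $0$ for some $N$. Thus $F$ is rational and $\bar F\in\N$.

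By \eqref{degs}, $\varphi$ and $\bar\varphi$ are of bounded type. This contradicts the case $n=1$ of Zhu-Lu-Zu's Theorem.
\end{proof}

\begin{corollary}\label{Sf}
Let $f,g\in H^\infty$ with $\deg_\N\bar f\ne2$. Then $T_{f+\bar g}$ is subnormal if and only if $g=\mu f+\nu$ for constants $\mu,\nu$ with $\mu=0$ or $|\mu|=1$.
\end{corollary}
\begin{proof}
The listed functions $g$ are exactly those for which $T_{f+\bar g}$ is analytic or normal \cite{BH}. If $T_{f+\bar g}$ is subnormal for any other $g$, then its symbol has degree $2$, by Theorem \ref{main} and Abrahamse's Theorem. By \eqref{degs}, so does $\bar f$.
\end{proof}

\begin{remark}
The hypothesis of Corollary \ref{Sf} holds for a residual set of functions $f$ in the disk algebra. For positive integers $m,N$, consider the set of $f$ for which $\sum_{j\le m}a_j\bar f^j=0$ for some $a_j$ in the unit ball of $H^\infty$ with $\max_{|z|\le1/2}|a_m(z)|\ge1/N$. This set is closed, by weak-$*$ compactness. By the proof of Corollary \ref{entire} it contains no transcendental entire function, so it is nowhere dense. Every $f$ with $\deg_\N\bar f<\infty$ lies in one of these sets.
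\end{remark}

Finally, we extend the theorem of Nakazi and Takahashi to all inner functions and treat piecewise rational symbols.

\begin{corollary}
Suppose $T_\varphi$ is weakly subnormal and one of the following holds:
\begin{description}
\item[(a)] $\varphi=q\bar\varphi$ for some inner function $q$;
\item[(b)] $\T$ is a countable union of measurable sets on each of which $\varphi$ agrees a.e.\ with a rational function.
\end{description}
Then $T_\varphi$ is either normal or analytic.
\end{corollary}
\begin{proof}
Suppose $T_\varphi$ is neither normal nor analytic, and use the notation of Theorem \ref{char}.

For (a), take $k=q$, which is nonconstant. Then $\varphi'=c-\varphi=\bar b$ with $b\in H^\infty$, and $e=\bar\varphi\bar b\in H^\infty$. We have $eb=\bar\varphi|b|^2$, and so
$$q\,eb=\varphi|b|^2=\overline{eb}.$$
Hence $eb$ is both analytic and co-analytic, and is therefore constant. Since $q$ is nonconstant, this constant is $0$. As $\varphi$ is not the zero function, $b$ vanishes on a set of positive measure. So $b=0$ and $\varphi=c\in H^\infty$, a contradiction.

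For (b), Abrahamse's Theorem shows that $\varphi\notin\N$. So $\varphi$ agrees with two different rational functions $r_1,r_2$ on sets of positive measure. An identity between elements of $\N$ that holds on a set of positive measure holds a.e. Hence $r_1$ and $r_2$ are the two roots of $X^2-sX+t$. It follows that there is a partition $\T=E_1\cup E_2$ into sets of positive measure with
$$(\varphi,\varphi')=(r_1,r_2)\ \text{ on }E_1,\qquad(\varphi,\varphi')=(r_2,r_1)\ \text{ on }E_2 .$$
Since $\bar r_1,\bar r_2\in\N$, the identity $r_j=k\bar r_j+g$ extends from $E_j$ to $\T$. Subtracting gives $r_1-r_2=k\,\overline{(r_1-r_2)}$, so $k$ is inner. By Theorem \ref{char}, $\overline{\varphi'}\in H^\infty$. This function equals $\bar r_2$ on $E_1$ and $\bar r_1$ on $E_2$. Therefore $r_1=r_2$, a contradiction.
\end{proof}

\end{document}
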